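# Heavy tails cost memory: the optimal high-probability rate needs quadratic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorbunov, Danilova and Gasnikov asked whether stochastic gradient methods can have the same high-probability guarantees under heavy-tailed noise as under light-tailed noise. We show that the answer depends on memory. At failure probability $\delta\le e^{-d}$, every method that stores $S$ bits loses a factor $\widetilde\Omega((d^2/S)^{1/5})$ in sample complexity, even on a quadratic with condition number one. In particular, sub-Gaussian mean estimation requires $\Omega(d^2)$ bits. Conversely, we give an efficient accelerated method that attains the optimal statistical rate with $\widetilde O(d^2)$ bits, so the quadratic threshold is tight up to logarithms. A variant also removes the confidence factor from the accelerated term. The results hold for noise with a finite $p$-th moment, $1<p\le2$.

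## 1. Introduction

### 1.1 Setting

Fix $p\in(1,2]$ and $\delta\in(0,1/10]$, and write
$$q=1-1/p,\qquad k=\log(1/\delta).$$
The norm $|\cdot|$ is Euclidean (Frobenius for matrices). The letters $C,c$ denote positive universal constants.

A centered random vector $\xi\in\mathbb R^d$ is *$(\sigma,r)$-noise* if
$$\mathbb E|\langle \xi,u\rangle|^p\le\sigma^p\quad(|u|\le 1),\qquad \mathbb E|\xi|^p\le(\sigma\sqrt r)^p .$$
For $p=2$ and covariance $\Sigma$, this means $\|\Sigma\|_{\rm op}\le\sigma^2$ and $\operatorname{tr}\Sigma\le r\sigma^2$. Thus $r\ge 1$ is an effective dimension.

We minimize a convex $f:\mathbb R^d\to\mathbb R$ with minimum $f^*$ and a minimizer satisfying $|x^*|\le R$. An oracle call at $x$ returns $\nabla f(x)$ plus fresh $(\sigma,r)$-noise, whose law may depend on $x$. Here $\nabla f$ is a subgradient selection with
$$|\nabla f(x)-\nabla f(y)|\le L|x-y|+G. \tag{1}$$
This covers smooth objectives ($G=0$) and Lipschitz objectives ($L=0$). All parameters are known.

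An algorithm *uses $S$ bits* if it keeps one of at most $2^S$ states between consecutive samples. Its queries, updates and output are arbitrary measurable functions of the state, the time, and a random seed of unlimited length. Updates also see the current sample exactly. Computation is free. In mean estimation we also allow $\ell$ passes over the samples, in the same order.

### 1.2 Previous results

After $N$ oracle calls, the known error bounds have a statistical term of order $\sigma R(m/N)^q$. Sample complexity is proportional to the factor $m$.

| Work | Factor $m$ | Resources |
|---|---|---|
| Clipped-SSTM [1], $p=2$ | $r\log(N/\delta)$ | $O(d)$ numbers |
| Clipped SGD, Das et al. [2], $p=2$ | $r+\sqrt r\,(k+\log\log N)$ | $O(d)$ numbers |
| Clipped SGD, Liu [3] | $r+\sqrt r\,k$ | $O(d)$ numbers |
| Zhang et al. [4], Lipschitz objectives | $r+k$ | possibly exponential in $d$ |
| Lower bound [3] | $r+k$ | unrestricted |

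For $p=2$, the factor $r+k$ gives the *sub-Gaussian rate*. Under Gaussian noise, ordinary stochastic gradient methods attain it while storing $O(d)$ numbers. Under heavy tails, the streaming guarantees of [2, 3, 5] fall short of it. Zhang et al. [4] name an efficient method with this rate as their main open problem.

In batch mean estimation the rate $((d+k)/N)^q$ is optimal and attainable [6, 7, 8, 9]. Wu, Wang and Deng [10] prove a logarithmic memory overhead for Gaussian mean estimation. I know of no earlier polynomial memory separation between light and heavy tails.

For smooth objectives, the deterministic term in [1] is $LR^2\log^2(N/\delta)/N^2$; see [11, 12] for extensions to $p<2$. Rudomanov et al. [13] determine the complexity up to constants under a norm-moment bound, provided $1/\delta$ is polynomial in the problem parameters. Their bound does not separate $r$ from $k$.

### 1.3 New results

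Let $\mathcal P$ be the class of laws of $X=\mu+\xi$ on $\mathbb R^d$, where $|\mu|\le1$ and $\xi$ is $(1,d)$-noise. For $p=2$, the noise condition is just $\operatorname{Cov}X\preceq I$.

**Theorem 1 (mean estimation).**

(a) Suppose $d\le \ell S\le d^2/32$, and put
$$b=\Big(\frac{d^2}{\ell S}\Big)^{1/5},\qquad m=\frac{k\,b}{48\log b}.$$
Assume $k\ge 8d/b^4$ and $N\ge m$. For every $\ell$-pass, $S$-bit estimator $\hat\mu$ based on $N$ i.i.d. samples, some law in $\mathcal P$ with $|\mu|\le\frac13(m/N)^q$ satisfies
$$\mathbb P\Big(|\hat\mu-\mu|\ge \tfrac1{18}(m/N)^q\Big)>\delta .$$

(b) There is a one-pass estimator using $O(d^2\log(2dN))$ bits whose error is at most $C((d+k)/N)^q$ with probability at least $1-\delta$, for every law in $\mathcal P$.

**Theorem 2 (optimization lower bound).** Assume the hypotheses of Theorem 1(a) with $\ell=1$, and let $\lambda=\sigma(m/N)^q/R$. Suppose $L\ge\lambda$ or $G\ge2\lambda R$. For every $S$-bit method making $N$ oracle calls, there is an instance with i.i.d. $(\sigma,d)$-noise on which the output $\hat x$ satisfies
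$$\mathbb P\Big(f(\hat x)-f^*\ge \tfrac1{648}\,\sigma R\,(m/N)^q\Big)>\delta.$$
If $L\ge\lambda$, the objective can be taken to be a quadratic with Hessian $\lambda I$.

Two consequences hold for $k\ge d$ and sufficiently large $N$.

- Taking $b$ to be a large constant shows that attaining the optimal rate within any fixed factor requires $\Omega(d^2)$ bits. In mean estimation, it requires passes times bits to be $\Omega(d^2)$.
- A method with $d^{1+o(1)}$ bits needs $d^{1/5-o(1)}$ times the optimal number of samples. This applies to every variant of clipping, normalization, momentum or Adam that stores $O(d)$ numbers at polylogarithmic precision.

**Theorem 3 (optimization upper bound).** Let $K\ge\log(7/\delta)$ be an integer, and put
$$\bar\sigma=\sigma\big(1+\sqrt{r/K}\big),\qquad \mathcal E=\bar\sigma R\,(K/N)^q.$$

(a) There is a method with $N$ oracle calls and $O(d\min\{d,K\}\log(2dN))$ bits such that, with probability at least $1-\delta$,
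$$f(\hat x)-f^*\le C\Big(\frac{K^2LR^2}{N^2}+\frac{GR}{\sqrt N}+\frac{KGR}{N}+\mathcal E\Big).$$

(b) If $G=0$ and $N\ge CK^{11}$, there is a method with $O(N)$ oracle calls, storing $O(d(K+\log N))$ real numbers, such that, with probability at least $1-\delta$,
$$f(\hat x)-f^*\le C\Big(\frac{LR^2}{N^2}+\mathcal E\Big).$$

Choosing $K\asymp r+k$ gives the optimal term $\mathcal E\asymp\sigma R((r+k)/N)^q$. For $p=2$, the choice $K\asymp k$ already gives it. If the noise covariance is at most $\Sigma$, part (b) then reaches accuracy $\varepsilon$ in
$$O\left(\sqrt{\frac{LR^2}{\varepsilon}}+\frac{R^2\big(\operatorname{tr}\Sigma+\|\Sigma\|_{\rm op}\log\frac1\delta\big)}{\varepsilon^2}+\log^{11}\frac1\delta\right)$$
calls. This is the complexity under Gaussian noise, plus an additive term depending only on $\delta$.

Both methods are efficient in real arithmetic. The main work in an iteration is $O(d\min\{d,K\}^2)$ arithmetic operations, one eigendecomposition of order at most $\min\{d,K\}+1$, and one monotone scalar equation. For the class (1), this resolves the efficiency question of [4].

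## 2. The lower bound

We hide the mean along a random direction $v$, as in the hidden-direction constructions of [14]. Outliers along $-v$ can cancel the mean. Doing so costs only about $(\log b)/b$ in log-probability per nonzero sample, but it leaves a spike in the covariance. We show that a small-memory algorithm can be made to miss this spike at a comparable cost.

This requires a bound on the KL divergence of the *null* law of the memory relative to the *planted* law. That is the reverse of the direction used in mutual-information arguments such as [15], which also use transport inequalities.

### 2.1 One block of samples

Let $\mathcal G$ be standard Gaussian measure. Talagrand's inequality [16] states that any law $\nu$ has a coupling $Y\sim\nu$, $Y_0\sim\mathcal G$ with $\mathbb E|Y-Y_0|^2\le2\,\mathrm{KL}(\nu\|\mathcal G)$.

**Lemma 4.** Let $A\subset\mathbb R^{n\times d}$ have $\mathcal G(A)>0$, and let $\nu=\mathcal G(\cdot\mid A)$. Let $a\in\mathbb R^n$ be random, with $\mathbb E\,aa^\top=bI$ and $|a|^2\le d/2$. Let $v\sim N(0,I_d/d)$ be independent of $a$. Then
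$$\mathbb E_{a,v}\log\frac{\mathcal G(A)}{\mathcal G(A-av^\top)}
\le \frac bd\log\frac1{\mathcal G(A)}+\frac{\mathbb E|a|^4}{2d}+\frac b{2d}\big(nd-\mathbb E_\nu|Y|^2\big).$$

*Proof.* Choose a coupling $Y\sim\nu$, $Y_0\sim\mathcal G$, not depending on $a$, such that $D=Y-Y_0$ satisfies $\mathbb E|D|^2\le2\log(1/\mathcal G(A))$.

Fix $a$ and let $s=|a|^2/d\le1/2$. With an independent standard Gaussian vector $g$, realize $v$ as
$$v=\frac{Y_0^\top a}{d}+\sqrt{\frac{1-s}{d}}\;g .$$
This vector has law $N(0,I_d/d)$. By data processing for mutual information,
$$I(Y;v)\le I(Y_0;v)=-\frac d2\log(1-s)\le\frac{|a|^2}2+\frac{|a|^4}{2d}. \tag{2}$$

Put $\Lambda(y,v)=\langle y^\top a,v\rangle-|a|^2|v|^2/2$. The Gaussian shift formula gives
$$\frac{\mathcal G(A-av^\top)}{\mathcal G(A)}=\int e^{\Lambda(y,v)}\,\nu(dy).$$
Apply the Gibbs inequality $\log\int e^\Lambda d\nu\ge\int\Lambda\,d\nu'-\mathrm{KL}(\nu'\|\nu)$, with $\nu'$ the law of $Y$ given $v$. Averaging over $v$ yields
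$$\mathbb E_v\log\frac{\mathcal G(A)}{\mathcal G(A-av^\top)}\le I(Y;v)-\mathbb E\Lambda(Y,v). \tag{3}$$
Since $\mathbb E|Y_0^\top a|^2=d|a|^2$, polarization gives
$$\mathbb E\Lambda(Y,v)=\frac{\mathbb E\langle Y^\top a,Y_0^\top a\rangle}{d}-\frac{|a|^2}2=\frac{\mathbb E|Y^\top a|^2-\mathbb E|D^\top a|^2}{2d}. \tag{4}$$
Substitute (2) and (4) into (3) and average over $a$. The identities $\mathbb E|a|^2=nb$, $\mathbb E_a|Y^\top a|^2=b|Y|^2$ and $\mathbb E_a|D^\top a|^2=b|D|^2$ give the claim. ∎

### 2.2 Proof of Theorem 1(a)

The hypotheses give $b\ge2$, $d\ge b^5\ge32$ and $k\ge16$.

**The hard laws.** Define laws $P,Q$ on $\{1,-b\}$ by
$$P(-b)=\frac1{(b+1)^2},\qquad Q(-b)=\frac1{b+1}.$$
Direct calculation gives
$$\mathbb E_Pa=\frac b{b+1},\quad \mathbb E_Pa^2\le2,\qquad
\mathbb E_Qa=0,\quad \mathbb E_Qa^2=b,\quad \mathbb E_Qa^4\le b^3,$$
and $\mathrm{KL}(Q\|P)\le\log(b+1)/b$.

For $v\in\mathbb R^d$, let $P_v$ be the law of
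$$X=\tfrac16(N/m)^{1/p}\,\zeta\,Y,\qquad Y=av+Z,$$
where $\zeta\sim\mathrm{Bernoulli}(m/N)$, $a\sim P$ and $Z\sim N(0,I_d)$ are independent. Its mean is $\rho v$, where
$$\rho=\frac{b}{6(b+1)}(m/N)^q,\qquad \tfrac19(m/N)^q\le\rho\le\tfrac16(m/N)^q.$$

Suppose $|v|\le2$. Then $\mathbb E\langle Y,u\rangle^2\le9$ for $|u|\le1$, and $\mathbb E|Y|^2\le9d$. So the $L^p$ norms of $\langle X,u\rangle$ and $|X|$ are at most $1/2$ and $\sqrt d/2$. Centering at most doubles them. Hence $P_v\in\mathcal P$, and its mean has norm at most $\frac13(m/N)^q$.

**Two experiments.** In both experiments, draw independently $v\sim N(0,I_d/d)$, the algorithm's seed $\omega$, and the pattern $\zeta=(\zeta_1,\dots,\zeta_N)$. Call a sample *active* if $\zeta_t=1$. The number $M$ of active samples has mean $m$. Inactive samples are zero. The $i$-th active sample is $\frac16(N/m)^{1/p}Y_i$, where:

- under $\mathbf P$, the $a_i$ are i.i.d. from $P$ and $Y_i=a_iv+Z_i$;
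- under $\mathbf Q$, the $a_i$ are i.i.d. from $Q$ and $Y_i=Z_i$.

Under $\mathbf P$, given $v$, the samples are i.i.d. from $P_v$. Under $\mathbf Q$, given $\zeta$, they are independent of $(a,v)$.

**The transcript.** Let $n=\lfloor d/b^3\rfloor\ge d/(2b^3)$. Split the active samples into consecutive blocks of size $n$, the last possibly shorter. The number of blocks is $J\le2Mb^3/d+1$. Let $\Pi$ record the memory state at the end of each block in each pass. It takes at most $2^{\ell JS}$ values, and the output is a function of $(\omega,\zeta,\Pi)$.

Fix $\omega$ and $\zeta$, and let $Y^{(j)}$ be the matrix whose rows are the $Y_i$ in block $j$. Let $a^{(j)}$ be the corresponding coefficient vector. For each transcript $\pi$,
$$\{\Pi=\pi\}=\bigcap_{j=1}^J\{Y^{(j)}\in A_j(\pi)\}, \tag{5}$$
where $A_j(\pi)$ is the set of blocks that produce the $\ell$ state transitions prescribed by $\pi$. Thus $\pi$ has probability $\prod_j\mathcal G(A_j(\pi))$ under $\mathbf Q$. Given $(a,v)$, it has probability $\prod_j\mathcal G(A_j(\pi)-a^{(j)}v^\top)$ under $\mathbf P$.

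Under $\mathbf Q$, each $a^{(j)}$ has second-moment matrix $bI$ and satisfies $|a^{(j)}|^2\le nb^2\le d/2$. Apply Lemma 4 to each $A_j(\pi)$, sum over $j$, and average over $\pi$ under $\mathbf Q$. The three terms contribute as follows.

1. The first terms sum to $b/d$ times the entropy of $\Pi$. This is at most
$$\frac bd\,\ell JS=\frac{Jd}{b^4}\le\frac{2M}b+\frac d{b^4}.$$
2. The second terms sum to at most $M(nb^2+b^3)/(2d)\le M/b$.
3. The third terms average to zero. Indeed, by (5), $\mathcal G(\cdot\mid A_j(\pi))$ is the law of $Y^{(j)}$ given $\Pi=\pi$, and $Y^{(j)}$ is standard Gaussian.

Now regard $\mathbf P$ and $\mathbf Q$ as laws of $(\omega,\zeta,v,a,\Pi)$. The chain rule gives
$$\mathrm{KL}(\mathbf Q\|\mathbf P)\le m\,\frac{\log(b+1)+3}{b}+\frac d{b^4}\le\frac{6m\log b}b+\frac k8=\frac k4. \tag{6}$$

**Failure.** Let $E=\{|v|\le2,\ |\hat\mu-\rho v|\ge\rho/2\}$. Under $\mathbf Q$, the output is independent of $v$. Markov's inequality gives $\mathbf Q(|v|>2)\le1/4$. By Anderson's inequality, a centered ball has the largest Gaussian measure among balls of its radius. Chebyshev's inequality therefore gives
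$$\mathbf Q\big(|v-\hat\mu/\rho|<\tfrac12\big)\le\mathbf Q\big(|v|^2<\tfrac14\big)\le\frac{32}{9d}\le\frac19.$$
Hence $\mathbf Q(E)\ge1/2$. Data processing gives
$$\mathrm{KL}(\mathbf Q\|\mathbf P)\ge\mathbf Q(E)\log\frac1{\mathbf P(E)}-\log2.$$
By (6), $\mathbf P(E)\ge e^{-k/2}/4>\delta$. So some $v$ with $|v|\le2$ has conditional failure probability greater than $\delta$. Since $\rho/2\ge\frac1{18}(m/N)^q$, the claim follows. ∎

### 2.3 Proof of Theorem 2

Take $f(x)=\frac\lambda2|x|^2-\sigma\langle\mu,x\rangle$, with oracle $\lambda x-\sigma X_t$. For the hard laws above, $x^*=\sigma\mu/\lambda$ has norm at most $R/3$. An $S$-bit optimization method gives the $S$-bit estimator $\hat\mu=\lambda\hat x/\sigma$. By Theorem 1(a), on some instance $|\hat x-x^*|\ge R/18$ with probability greater than $\delta$. On that event, $f(\hat x)-f^*\ge\lambda R^2/648$.

If instead $G\ge2\lambda R$, replace $|x|^2/2$ by $R|x|-R^2/2$ for $|x|>R$, and change the known part of the oracle accordingly. Then (1) holds with $L=0$. The function is unchanged within distance $R/18$ of $x^*$, so convexity gives the same bound. ∎

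## 3. An online filter

Norm clipping cannot distinguish large observations that point in unrelated directions from large observations that align. Our filter keeps a variance budget for each direction and rejects observations that would overspend it.

Controlling the mean through the second moment is the idea behind spectral filtering in robust statistics [17]. We combine it with a barrier potential in the spirit of [18] and the shrinking step of Frequent Directions [19].

Put $V=16K$ and $A_0=0$. Eigenvalues $\lambda_j$ are listed in decreasing order, with $\lambda_j=0$ for $j>d$. At step $t\le N$, the filter receives a vector $h_t$ and a direction $u_t$ with $|u_t|\le1$.

1. Put $H_t=VI-A_{t-1}$. Let $e_t$ minimize $e^\top H_t^{-1}e$ subject to $|h_t-e|\le1$.
2. If $e_t^\top H_t^{-1}e_t\le\frac12$ and $|\langle h_t,u_t\rangle|\le2$, *accept* and output $\hat h_t=h_t$. Otherwise *reject*, output $\hat h_t=0$, and reset $e_t=0$.
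3. Put $B_t=A_{t-1}+e_te_t^\top$ and $\nu_t=\max\{V/N,\lambda_{K+1}(B_t)\}$. Set $A_t=(B_t-\nu_tI)_+$.

The test ensures $e_te_t^\top\preceq H_t/2$, so $B_t\prec VI$ and $A_t\prec VI$. The rank of $A_t$ is at most $s=\min\{d,K\}$. In the eigenbasis of $A_{t-1}$, step 1 reduces to a scalar equation for a Lagrange multiplier.

**Finite precision.** The proof below allows $A_t$ to be any positive semidefinite matrix that is within $V/N$ of $(B_t-\nu_tI)_+$ in operator norm and whose ordered eigenvalues are no larger. To obtain one, round the eigenvalues down to multiples of $V/(2N)$. Then replace the orthonormal $d\times s$ eigenvector matrix by a nearest point of a fixed $1/(4N)$-net of such matrices, in operator norm. There is such a net with at most $(1+8N)^{ds}$ points, so the state takes $O(ds\log(2N))$ bits.

**Lemma 5.** Let $h_t=\mu_t+\xi_t$ be adapted to a filtration, with $\mu_t$ and $u_t$ predictable. Suppose that $\mathbb E_{t-1}\xi_t=0$ and
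$$\sup_{|w|\le1}\mathbb E_{t-1}|\langle\xi_t,w\rangle|^p\le\frac KN,\qquad \mathbb E_{t-1}|\xi_t|^p\le\frac{K^{1+p/2}}N. \tag{7}$$
Fix $u$ with $|u|\le1$, and put $\theta_t=\hat h_t-\mu_t$. With probability at least $1-5e^{-K}$, every $t\le N$ with $\max_{i\le t}|\mu_i|\le1$ satisfies
$$\sum_{i\le t}\langle\theta_i,u-u_i\rangle\le CK,\qquad \sum_{i\le t}|\theta_i|^2\le CK^2. \tag{8}$$

*Proof.* **Step 1: concentration.** For $|y|\le1$ we have $e^y\le1+y+y^2$. Let $Y_i\in[-1,1]$ be adapted. The maximal inequality for nonnegative supermartingales shows that, with probability at least $1-e^{-K}$,
$$\sum_{i\le t}Y_i\le K+\sum_{i\le t}\mathbb E_{i-1}(Y_i+Y_i^2)\quad\text{for all }t. \tag{9}$$

Let $\tau_i=\langle\xi_i,u-u_i\rangle/2$, and let $\phi$ denote clipping to $[-1,1]$. Apply (9) to
$$\chi_i=\min\{1,\,2\xi_i^\top H_i^{-1}\xi_i\}$$
and to the four sequences
$$\mathbf 1\{|\langle\xi_i,u_i\rangle|>1\},\qquad \mathbf 1\{|\tau_i|>1\},\qquad \phi(\tau_i),\qquad \min\{1,|\xi_i|^2/K\}. \tag{10}$$
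By (7), each variable in (10) has conditional mean and second moment at most $K/N$. For $\phi(\tau_i)$, this uses $\mathbb E_{i-1}\tau_i=0$ and $|\phi(\tau)-\tau|\le|\tau|^p$. So all their partial sums are at most $3K$.

Work on these five events, and fix $t$ with $\max_{i\le t}|\mu_i|\le1$. All sums below are over $i\le t$.

**Step 2: the budget is rarely exceeded.** Define
$$D=\sum\chi_i,\qquad \Psi(A)=-\log\det(I-A/V),$$
$$\Omega_i=(VI-A_i)^{-1}-I/V\succeq0,\qquad w_i=\operatorname{tr}\Omega_i.$$
The vector $\xi_i$ is feasible in step 1 of the filter, because $|h_i-\xi_i|=|\mu_i|\le1$. So, whether or not the step is accepted,
$$\Psi(B_i)-\Psi(A_{i-1})=-\log(1-e_i^\top H_i^{-1}e_i)\le2e_i^\top H_i^{-1}e_i\le\chi_i. \tag{11}$$
Each positive eigenvalue of $A_i$ is smaller than the corresponding eigenvalue of $B_i$ by at least $V/N$. By convexity of $x\mapsto-\log(1-x/V)$,
$$\Psi(B_i)-\Psi(A_i)\ge\frac VN\sum_{j:\,\lambda_j(A_i)>0}\frac1{V-\lambda_j(A_i)}\ge\frac VN\,w_i.$$
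Since $\Psi(A_0)=0$ and $\Psi(A_t)\ge0$, telescoping gives
$$\sum w_i\le ND/V. \tag{12}$$

Next we bound the conditional mean of $\chi_i$. A standard normal scalar has $p$-th absolute moment at least $1/2$. Hence, for a predictable $\Omega\succeq0$ and an independent standard Gaussian vector $g$,
$$\mathbb E_{i-1}(\xi_i^\top\Omega\xi_i)^{p/2}\le2\,\mathbb E_g\mathbb E_{i-1}|\langle\xi_i,\Omega^{1/2}g\rangle|^p\le\frac{2K}N(\operatorname{tr}\Omega)^{p/2}.$$
Use $H_i^{-1}=I/V+\Omega_{i-1}$ and $\min\{1,x\}\le x^{p/2}\le1+x$ to obtain
$$\mathbb E_{i-1}\chi_i\le\frac KN(6+4w_{i-1}).$$
Now (9), (12) and $w_0=0$ give $D\le13K+8KD/V=13K+D/2$. Thus $D\le26K$.

**Step 3: the accepted outliers do not align.** By (11), $\sum|e_i|^2\le VD/2\le13KV$. Passing from $B_i$ to $A_i$ lowers the trace by at least $(K+1)\lambda_{K+1}(B_i)$. The total decrease in trace is at most $\sum|e_i|^2$. Hence $\sum\nu_i\le V+13V$. Including the rounding errors,
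$$\sum e_ie_i^\top=A_t+\sum(B_i-A_i)\preceq(V+14V+V)I=256K\,I. \tag{13}$$

**Step 4: conclusion.** Call $i$ *exceptional* if $\chi_i=1$, or $|\langle\xi_i,u_i\rangle|>1$, or $|\tau_i|>1$. There are at most $32K$ exceptional steps. Every other step is accepted and satisfies $\langle\theta_i,u-u_i\rangle=2\phi(\tau_i)$.

On an accepted step, $\theta_i=\xi_i$, $|\xi_i-e_i|\le2$ and $|\langle\xi_i,u_i\rangle|\le3$. On a rejected step, $|\theta_i|\le1$. In both cases,
$$\langle\theta_i,u-u_i\rangle\le2\phi(\tau_i)+7+|\langle e_i,u\rangle|.$$
Use this bound on the exceptional steps. Cauchy–Schwarz and (13) give
$$\sum\langle\theta_i,u-u_i\rangle\le6K+7\cdot32K+\sqrt{32K\cdot256K}\le CK.$$

Finally, an accepted step has $|\xi_i|^2\le(2+\sqrt{8K})^2\le24K$. By the last sequence in (10), accepted steps contribute at most $72K^2$ to $\sum|\theta_i|^2$. Rejected steps contribute at most $32K$. ∎

**Proof of Theorem 1(b).** Take $K=\lceil k\rceil+2d+2$. If $N<K$, output zero. Otherwise run the filter on $h_t=(K/N)^{1/p}X_t$ with $u_t=0$, and output
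$$\hat\mu=\frac{(N/K)^{1/p}}N\sum_t\hat h_t.$$
Condition (7) holds, and $|\mu_t|\le1$. Apply Lemma 5 to each point of a $\frac12$-net of the unit sphere with at most $5^d$ points. With probability at least $1-\delta$, we get $|\sum_t\theta_t|\le CK$, that is, $|\hat\mu-\mu|\le C(K/N)^q$.

Each output $\hat h_t$ has norm at most $1+\sqrt{8K}$. So the running sum can be kept in $O(d\log(2dN))$ bits, with total rounding error at most one. ∎

## 4. The accelerated method

### 4.1 The common scheme

We use the similar-triangles scheme underlying [1], with the filter in place of clipping. Let
$$\alpha_t=\gamma t,\qquad W_t=\gamma t(t+1)/2,\qquad y_0=z_0=0,$$
where
$$\gamma\le\gamma_0:=\min\Big\{\frac1{4L},\ \frac R{GN^{3/2}},\ \frac R{\bar\sigma K^qN^{1+1/p}}\Big\}.$$
In particular, $L\alpha_t^2/W_t\le1/2$. Iteration $t$ is as follows.

1. Set $x_t=(W_{t-1}y_{t-1}+\alpha_tz_{t-1})/W_t$. Choose a *center* $c_t$, specified below.
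2. Query $g_t$ at $x_t$. Feed $h_t=(K/R)\alpha_t(g_t-c_t)$ and $u_t=z_{t-1}/R$ to the filter. Put $\hat g_t=g_t$ if it accepts and $\hat g_t=c_t$ otherwise.
3. Let $z_t$ be the projection of $z_{t-1}-\alpha_t\hat g_t$ onto $\{|z|\le R\}$. Set $y_t=(W_{t-1}y_{t-1}+\alpha_tz_t)/W_t$.

The output is $y_N$. Call $c_t$ *valid* if $\alpha_t|\nabla f(x_t)-c_t|\le R/K$. This is the condition $|\mu_t|\le1$ of Lemma 5. The choice of $\gamma_0$ ensures (7). From now on we work on the event of Lemma 5 with $u=x^*/R$.

Define
$$\Phi_t=W_t(f(y_t)-f^*)+\tfrac12|z_t-x^*|^2,\qquad \Delta_t=z_t-z_{t-1},$$
$$\mathcal D_t=f(y_{t-1})-f(x_t)-\langle\nabla f(x_t),y_{t-1}-x_t\rangle\ge0.$$

**Lemma 6.** If $c_1,\dots,c_t$ are valid, then
$$\Phi_t+\sum_{i\le t}\Big(\tfrac18|\Delta_i|^2+W_{i-1}\mathcal D_i\Big)\le C_1R^2, \tag{14}$$
where $C_1$ is a universal constant.

*Proof.* Integrating (1) along a segment gives
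$$f(y)\le f(x)+\langle\nabla f(x),y-x\rangle+\tfrac L2|y-x|^2+G|y-x|. \tag{15}$$
Apply this with $y_i-x_i=\alpha_i\Delta_i/W_i$. Use the definition of $\mathcal D_i$ and convexity between $x_i$ and $x^*$. We obtain
$$\begin{aligned}W_i(f(y_i)-f^*)\le{}& W_{i-1}(f(y_{i-1})-f^*)-W_{i-1}\mathcal D_i\\&+\alpha_i\langle\nabla f(x_i),z_i-x^*\rangle+\tfrac14|\Delta_i|^2+G\alpha_i|\Delta_i|.\end{aligned}$$
The projection satisfies
$$\alpha_i\langle\hat g_i,z_i-x^*\rangle\le\tfrac12|z_{i-1}-x^*|^2-\tfrac12|z_i-x^*|^2-\tfrac12|\Delta_i|^2.$$
Put $\eta_i=\alpha_i(\hat g_i-\nabla f(x_i))=(R/K)\theta_i$. Combining the two inequalities and applying Young's inequality gives
$$\Phi_i+\tfrac18|\Delta_i|^2+W_{i-1}\mathcal D_i\le\Phi_{i-1}+\langle\eta_i,x^*-z_{i-1}\rangle+4|\eta_i|^2+4G^2\alpha_i^2.$$
Sum over $i\le t$. By (8), both sums involving $\eta_i$ are at most $CR^2$. Also $\Phi_0\le R^2/2$ and $G^2\sum\alpha_i^2\le R^2$. ∎

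If all centers are valid, it follows that
$$f(y_N)-f^*\le\frac{2C_1R^2}{\gamma N^2}. \tag{16}$$

### 4.2 Proof of Theorem 3(a)

Take $c_t=0$ and
$$\gamma=\min\Big\{\gamma_0,\ \frac c{K^2L},\ \frac{cR}{KGN}\Big\}.$$
Minimizing the right side of (15) over $y$ gives
$$|\nabla f(x)|\le G+\sqrt{2L(f(x)-f^*)}.$$
In particular $|\nabla f(x^*)|\le G$, and so $|\nabla f(x_1)|\le2G+LR$.

We prove validity by induction. For $t\ge2$, we have $W_{t-1}\ge\gamma t^2/4$ and $|x_t-y_{t-1}|\le4R/t$. If the earlier centers are valid, then (14) and (1) give
$$\alpha_t|\nabla f(x_t)|\le2\gamma NG+R\sqrt{8C_1L\gamma}+4L\gamma R.$$
The same bound holds for $t=1$. For a sufficiently small universal $c$, it is at most $R/K$. Thus every center is valid, and (16) gives the stated rate.

To count bits, round the coordinates of $y_t$ and $z_t$ toward zero to multiples of $R/(N^3\sqrt d)$ after each iteration. The points stay in the ball of radius $R$, on which $f$ is $(2G+2LR)$-Lipschitz. Since $W_t(2G+2LR)\le CN^2R$, rounding adds at most $CR^2/N$ to $\Phi_t$ per iteration. This changes only $C_1$. The two vectors take $O(d\log(2dN))$ bits, and the only other state is that of the filter. ∎

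### 4.3 Proof of Theorem 3(b)

Now $G=0$, and we take $\gamma=\gamma_0$. Estimating a reliable center at every iteration would multiply the cost by a logarithmic factor. Instead, we use convexity to certify one center for a whole window of future iterations. Put
$$J=K+\lceil\log N\rceil,\qquad \iota=\frac R{32J^3}.$$

**Reliable estimates.** We use the selection rule of Nemirovski and Yudin [20]. Query a point $x$ a total of $8J$ times. By Markov's and Hoeffding's inequalities, with probability at least $1-e^{-J}$, more than half of the answers are within $4\sigma\sqrt r$ of $\nabla f(x)$. Select an answer within $8\sigma\sqrt r$ of more than half of the answers, or any answer if there is none. On this event its error is at most $12\sigma\sqrt r$.

The definition of $\gamma_0$ and $K\le N$ give $\alpha_N\sigma\sqrt r\le R/\sqrt N$. Since $N\ge CK^{11}$ with $C$ large, the error is at most $\iota/(4\alpha_N)$. We form at most $2N$ estimates, so all of them have this accuracy with probability at least $1-2e^{-K}$. Work on this event too.

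**Choosing centers.** A *refresh* at time $t$ forms the forecast
$$\bar x_i=\frac{W_tx_t+(W_i-W_t)z_{t-1}}{W_i},\qquad t\le i\le t+J.$$
It computes reliable estimates $c_t$ at $x_t$ and $c_t'$ at $\bar x_{t+J}$. The refresh is *certified* if $t\ge J$ and $\alpha_t|c_t-c_t'|\le\iota$.

At time $i$, let $t$ be the time of the latest refresh. We reuse $c_i=c_t$ if that refresh was certified, $i\le t+J$, and
$$L\alpha_i|x_i-\bar x_i|\le R/(4J).$$
Otherwise, and at $i=1$, we refresh.

**All centers are valid.** A newly estimated center is valid by its accuracy. Consider a reused center. Certification gives
$$\alpha_t|\nabla f(\bar x_{t+J})-\nabla f(x_t)|\le2\iota.$$
Also $|\bar x_{t+J}-x_t|\le2RJ\alpha_{t+J}/W_{t+J}$, so $L\alpha_t|\bar x_{t+J}-x_t|\le RJ$.

The point $\bar x_i$ lies on the segment from $x_t$ to $\bar x_{t+J}$. Cocoercivity of $\nabla f$, followed by monotonicity along this segment, gives
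$$\begin{aligned}|\nabla f(\bar x_i)-\nabla f(x_t)|^2&\le L\langle\nabla f(\bar x_i)-\nabla f(x_t),\bar x_i-x_t\rangle\\&\le L\langle\nabla f(\bar x_{t+J})-\nabla f(x_t),\bar x_{t+J}-x_t\rangle\le\frac{2\iota RJ}{\alpha_t^2}.\end{aligned}$$
Since $\alpha_i\le2\alpha_t$, the triangle inequality yields
$$\alpha_i|\nabla f(x_i)-c_t|\le\frac R{4J}+\frac R{2J}+\frac\iota4\le\frac RK.$$
So (14) holds for $t=N$, and (16) gives the stated error.

**Counting calls.** For $j<N$, let
$$\varepsilon_j=|\Delta_j|+\alpha_j|\nabla f(x_{j+1})-\nabla f(x_j)|.$$
Smoothness gives $\alpha_j|\nabla f(y_j)-\nabla f(x_j)|\le|\Delta_j|/2$. Smoothness and convexity give
$$\alpha_j^2|\nabla f(x_{j+1})-\nabla f(y_j)|^2\le2L\alpha_j^2\mathcal D_{j+1}\le W_j\mathcal D_{j+1}.$$
By (14), $\sum_j\varepsilon_j^2\le CR^2$.

Call $t\in[J,N-J]$ *calm* if $\sum_{j=t}^{t+J-1}\varepsilon_j\le\iota/(4J)$. At any other $t$ in this range, Cauchy–Schwarz gives
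$$\sum_{j=t}^{t+J-1}\varepsilon_j^2\ge\frac{\iota^2}{16J^3}=\frac{cR^2}{J^9}.$$
Each index lies in at most $J$ windows. Hence only $O(J^{10})$ times in $[1,N]$ are not calm.

Suppose a refresh occurs at a calm time $t$. For $t\le i\le t+J$, the recursions give
$$W_i(x_i-\bar x_i)=\sum_{j=t}^{i-1}\alpha_j(z_j-z_{t-1})+\alpha_i(z_{i-1}-z_{t-1}).$$
There are at most $J+1$ terms, each of norm at most $\alpha_i\iota/(4J)$. Thus $L\alpha_i|x_i-\bar x_i|\le\iota/4$. Calmness also gives $\alpha_t|\nabla f(x_{t+J})-\nabla f(x_t)|\le\iota/4$. Adding the two estimation errors, we get $\alpha_t|c_t-c_t'|\le\iota$. So the refresh is certified, and its center is reused for the next $J$ iterations.

There are therefore at most $N/J+O(J^{10})$ refreshes, each costing $16J$ calls. The total number of calls is $O(N+J^{11})=O(N)$. We stop the method if it exceeds this budget, which does not happen on the events above. The failure probability is at most $7e^{-K}\le\delta$. The filter and the reliable estimates store $O(dJ)$ numbers. ∎

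## 5. What remains open

For $\delta\le e^{-d}$ and $r=d$, Theorems 1–3 determine the memory needed for the optimal statistical rate: it is $d^2$ up to a logarithmic factor. They do not determine the whole trade-off below that threshold. With near-linear memory, the loss in sample complexity lies between $d^{1/5-o(1)}$ and the $d^{1/2}$ achieved by clipping.

There is also an intermediate range of confidence levels. Clipping is optimal for $k\lesssim\sqrt d$ [2, 3]. Theorem 2 gives a polynomial loss for near-linear memory once $k\ge d^{4/5+\eta}$, for any fixed $\eta>0$. The range between these is open.
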